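\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\jac}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
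\newcommand{\rt}{\sqrt{\delta}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Prime values of $f(x,y^{2})$ over number fields]
{Prime values of $f(x,y^{2})$ over arbitrary number fields
and alternating extensions ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bateman--Horn asymptotic formula for the thin polynomial $f(x,y^{2})$,
where $f$ is any irreducible binary quadratic form over any number field.
In particular, $x^{2}+y^{4}$ represents infinitely many prime elements
in every number field over which it is irreducible.
This extends the theorems of Friedlander--Iwaniec and Xiao, which concern $\Q$.
Local conditions may be prescribed at finitely many places.
As an application, we obtain infinitely many $A_{4}$-extensions and $A_{5}$-extensions
with exactly one ramified prime over a large class of number fields.
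\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Bunyakovsky and Bateman--Horn predict that an irreducible polynomial
without a fixed prime divisor takes prime values, and with what frequency.
They make sense in any number of variables and over any number field.
For linear polynomials and binary quadratic forms,
they follow from the work of Hecke and Mitsui \cite{Mitsui} on the distribution of prime elements.

The situation is different for \emph{thin} polynomials,
whose values in the natural range fill only $O(X^{1-c})$ of the ideals of norm up to $X$.
The first example was settled by Friedlander and Iwaniec \cite{FI},
who counted the rational primes of the form
\begin{equation}\label{FIpoly}
 x^{2}+y^{4}.
\end{equation}
Heath-Brown \cite{HB} then treated $x^{3}+2y^{3}$,
and his theorem was extended to binary cubic forms by Heath-Brown and Moroz \cite{HBM}
and to incomplete norm forms by Maynard \cite{Maynard}.
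As for \eqref{FIpoly}, Milovic \cite{Milovic} imposed certain congruence conditions on $x$ and $y$,
Heath-Brown and Li \cite{HBL} restricted $y$ to primes,
and Merikoski \cite{Merikoski} replaced $y^{2}$ by $y^{2}+1$.
The result closest to ours is that of Xiao \cite{Xiao},
who treated $f(x,y^{2})$ for irreducible binary quadratic forms $f$ over $\mathbb{Z}$.

All of these theorems are about rational primes,
and so are the recent results \cite{GS,AW} on simultaneous prime values of linear forms and a quadratic form.
Over a general number field, Kai \cite{Kai} established the conjecture
for systems of linear forms of finite complexity.
To our knowledge, however, the predicted asymptotic formula has not been proved for a thin polynomial
over any number field other than $\Q$.

We prove it for $f(x,y^{2})$ over every number field.
Let $F$ be a number field of degree $k$ with ring of integers $\cO$,
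and let $\kappa_{F}$ be the residue of $\zeta_{F}(s)$ at $s=1$.
We give $F_{\infty}=F\otimes\mathbb{R}$ the Haar measure for which $\cO$ has covolume $1$.
Put $\Lambda_{\cO}(\alpha)=\log N\fp$ if $\alpha\cO$ is a positive power of a nonzero prime ideal $\fp$,
and $\Lambda_{\cO}(\alpha)=0$ otherwise.

\begin{theorem}\label{main}
Let $f\in\cO[x,y]$ be a binary quadratic form which is irreducible over $F$,
and let $\Omega\subset F_{\infty}^{2}$ be a bounded set whose boundary has measure zero.
Then, as $T\to\infty$,
\[
 \sum_{\substack{(x,y)\in\cO^{2}\\ (x/T^{2},\,y/T)\in\Omega}}\Lambda_{\cO}\bigl(f(x,y^{2})\bigr)
 =\Bigl(\frac{\mathfrak{S}\vol(\Omega)}{\kappa_{F}}+o(1)\Bigr)T^{3k},
 \qquad
 \mathfrak{S}=\prod_{\fp}\frac{1-\omega(\fp)/N\fp^{2}}{1-1/N\fp}.
\]
Here $\omega(\fp)$ is the number of zeros of $f(x,y^{2})$ in $(\cO/\fp)^{2}$,
and the product is ordered by norm.
If no prime ideal divides all values of $f(x,y^{2})$, then $\mathfrak{S}>0$,
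and $f(x,y^{2})$ represents infinitely many pairwise non-associate prime elements of $\cO$.
\end{theorem}

For instance, the last assertion applies to \eqref{FIpoly} whenever $\sqrt{-1}\notin F$.
We deduce Theorem \ref{main} from a version with local conditions.
Let $\delta\in F$ be a non-square and $E=F(\rt)$.
Let $S$ be a finite set of places of $F$ containing the archimedean ones,
and let $R$ be the ring of $S$-integers.
We call $S$ \emph{admissible} if $2\delta\in R^{\times}$
and both $R$ and $R_{E}=R[\rt]$ are principal ideal domains.
Every finite set of places is contained in an admissible one.
We give $F_{S}=\prod_{v\in S}F_{v}$ the Haar measure for which $R$ has covolume $1$,
and we let positive real numbers act on $F_{S}$ through the archimedean components only.
We define $\Lambda_{R}$ in the same way as $\Lambda_{\cO}$.

\begin{theorem}\label{mainS}
Let $S$ be admissible, and let $\kappa_{S}$ be the residue at $s=1$ of the zeta function of $R_{E}$.
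If $\Omega\subset F_{S}^{2}$ is bounded and its boundary has measure zero, then
\[
 \sum_{\substack{(x,y)\in R^{2}\\ (x/T^{2},\,y/T)\in\Omega}}\Lambda_{R}(x^{2}-\delta y^{4})
 =\Bigl(\frac{\vol(\Omega)}{\kappa_{S}}+o(1)\Bigr)T^{3k}.
\]
\end{theorem}

This has a consequence for the minimal ramification problem in inverse Galois theory (cf.\ \cite{BM,KNS}).

\begin{corollary}\label{galois}
Suppose that every prime of $F$ above $2$ has even residue degree.
\begin{enumerate}
\item If $\sqrt{-3}\notin F$, then for infinitely many primes $\fq$ there is a tame $A_{4}$-extension of $F$
whose only ramified finite prime is $\fq$.
If $F$ is also totally imaginary,
then infinitely many cyclic cubic extensions of $F$ of prime conductor have even class number.
\item If $\sqrt{5}\notin F$, then for infinitely many primes $\fq$ there is a tame $A_{5}$-extension of $F$
whose only ramified finite prime is $\fq$.
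\end{enumerate}
\end{corollary}

Kisilevsky, Neftin and Sonn \cite[\S5]{KNS} raised the question on cyclic cubic fields over $\Q$
and regarded it as out of reach.
Our hypothesis at $2$ excludes $\Q$, so we do not answer it there.
Both parts of the corollary apply, for example, to $\Q(\sqrt{-11})$.

The only information on $L$-functions that we use is the Siegel--Walfisz theorem for Hecke characters.
The following M\"obius form comes by the usual contour shift from the classical zero-free region
and Siegel's bound; see \cite{Mitsui} and \cite[Ch.~5, especially Theorem 5.35]{IK}.

\begin{theorem}[Siegel--Walfisz]\label{SW}
Fix a number field and $A,B>0$. Then
$\sum_{N\fn\le x}\mu(\fn)\xi(\fn)\ll x(\log x)^{-A}$,
uniformly for unitary Hecke characters $\xi$, primitive or not,
for which the norm of the modulus and the archimedean parameters are $O((\log x)^{B})$.
\end{theorem}

In \S2 we reduce a smoothed form of Theorem \ref{mainS} to estimates for linear and bilinear sums.
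The linear sums are estimated in \S3.
In \S4 we bound some sums of Jacobi symbols, and in \S5 we use them to estimate the bilinear sums.
Theorems \ref{main} and \ref{mainS} are proved in \S6.
In \S7 we write down the polynomials of degrees $4$ and $5$ which give Corollary \ref{galois}.

A word on the method is in order.
The plan of \S\S3--5 is that of Friedlander and Iwaniec \cite{FI}.
From them we take the dispersion argument, the flipping and enlarging of moduli,
and the Jacobi--Kubota symbol.
The spacing argument in \S3 goes back to Fouvry and Iwaniec \cite{FoI},
and related spin symbols over number fields were studied in \cite{FIMR}.
Four changes make the plan work over any base field.
We work in $F_{S}$, so that units, ideal classes and dyadic primes are absorbed into test functions.
We derive the identities for the Jacobi--Kubota symbol from the Steinberg relation for Hilbert symbols.
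We prove the linear estimate in mean square, which also disposes of the degenerate terms in the dispersion.
Finally, we replace the asymptotic sieve \cite{FI2} by a smoothed Vaughan identity,
using the known fact that smoothly truncated M\"obius sums concentrate on almost primes (cf.\ \cite{GKM}).
We make no attempt to quantify the error term.

\section{Counting primes from linear and bilinear sums}

\subsection{Notation}
Until \S6 we fix $\delta$ and an admissible set $S$. Put
\[
 X=T^{4k},\qquad L=\log X,\qquad E_{S}=F_{S}\oplus F_{S}\rt .
\]
The letter $C$ denotes a constant depending only on $F,\delta,S$, which may change from line to line.
The letters $A,B$ denote arbitrarily large constants.
A quantity is \emph{negligible} if it is $O(X^{-A})$ for every $A$.

For $x\in F_{S}$ let $|x|=\prod_{v\in S}|x|_{v}$, with normalized absolute values.
Thus $|x|=\#(R/xR)$ for $0\neq x\in R$, and $|Tx|=T^{k}|x|$.
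For $z=r+s\rt\in E_{S}$ put
\[
 \re z=r,\quad \im z=s,\quad \bar z=r-s\rt,\quad n(z)=z\bar z,\quad \nm{z}=|n(z)|.
\]
We call $z\in R_{E}$ \emph{primitive} if $r$ and $s$ are coprime.
Gothic letters other than $\fp$ denote nonzero ideals of $R_{E}$, and $\nm{\fn}$ is the absolute norm.
The functions $\mu,\Lambda,\tau,\varphi$ have their usual meanings for ideals.
By the unit theorem, each nonzero ideal of $R$ has a generator $e$
with $e/|e|^{1/k}$ in a fixed compact subset of $F_{S}^{\times}$.
Likewise, each nonzero ideal of $R_{E}$ has a generator $w$
with $w/\nm{w}^{1/2k}$ in a fixed compact subset of $E_{S}^{\times}$.
We call such generators \emph{balanced}.
Sums over divisors or moduli run over ideals, each represented by a balanced generator.
We write $|d|\sim D$ for $D\le|d|<2D$.
We fix a character $\psi$ of $F_{S}$ for which $R$ is its own dual lattice.

We use the following standard facts. A \emph{box} is a product of balls in the fields $F_{v}$.

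\smallskip
(F1) A box of volume $V$ in $F_{S}$ contains $O(1+V/|q|)$ elements of a residue class modulo $q$,
and $O(1+VH^{2})$ elements of $F$ whose denominator has norm at most $H$.
If it is centred at $0$, it contains $O(V/|q|)$ nonzero multiples of $q$.
To see this, subdivide the box at an archimedean place and use $|x|\ge1$ for $0\ne x\in R$.
A box centred at $0$ with radii at most $X^{O(1)}$ contains $L^{O(1)}$ generators of a given nonzero ideal.
The last statement also holds in $E_{S}$.

\smallskip
(F2) For $Q\ge1$, we write $G\in\cF(Q)$ if $G$ is a function on $F_{S}^{m}$ with the following properties.
It is supported in a fixed compact set,
its archimedean derivatives of each order $j\ge0$ are $O_{j}(Q^{j})$,
and at each finite $v\in S$ it is invariant under translation by a ball of radius $\gg1/Q$.
The Fourier transforms of such functions have a common majorant which is $O(1)$,
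has integral $O(Q^{C})$, and decays rapidly outside a box of radii $O(Q^{C})$.
Hence Fourier inversion separates the variables of $G$ at the cost of a factor $O(Q^{C})$.
If $Q$ is a fixed positive power of $X$,
then Poisson sums may be truncated to such a box with negligible error.

\smallskip
(F3) (The large sieve.) Fix a box $\mathcal{B}\subset F_{S}^{m}$ centred at $0$, and let $U\ge1$.
Suppose that each translate of $U^{-1}\mathcal{B}$ contains at most $K$ of the points $\xi_{i}\in F_{S}^{m}/R^{m}$.
If $\gamma$ is supported on the points of $R^{m}$ in a translate of $U\mathcal{B}$,
then duality and Poisson summation give
\[
 \sum_{i}\Bigl|\sum_{h}\gamma(h)\psi(h\cdot\xi_{i})\Bigr|^{2}\ll KU^{km}\sum_{h}|\gamma(h)|^{2}.
\]

\subsection{The reduction}
Let $\cU=\{(x,y)\in F_{S}\times F_{S}^{\times} : x+y^{2}\rt\in E_{S}^{\times}\}$.
Fix $W\in\cF(1)$ which is nonnegative and has compact support in $\cU$. Put
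\[
 a(z)=\sum_{\substack{x,c\in R\\ x+c^{2}\rt=z}}W(x/T^{2},c/T),
 \qquad a(\fn)=\sum_{zR_{E}=\fn}a(z).
\]
These weights are supported on norms $\asymp X$. The aim of this section is the following formula.

\begin{proposition}\label{smooth}
We have $\sum_{\fn}a(\fn)\Lambda(\fn)=(\kappa_{S}^{-1}\int W+o(1))X^{3/4}$.
\end{proposition}

We deduce it from two estimates, which are proved in \S3 and \S5. Put
\[
 g(\fd)=\frac{1}{\nm{\fd}}\sum_{t^{2}\mid\fd}\varphi(t)=\frac{|t_{0}|}{\nm{\fd}},
\]
where $t$ runs over ideals of $R$, and $t_{0}$ is the one of largest norm with $t_{0}^{2}\mid\fd$.
Note that $g(\fd)\le\nm{\fd}^{-3/4}$, and that $g(\fd)=1/\nm{\fd}$ for squarefree $\fd$. Define
\[
 \mathcal{A}(\fd,G)=\sum_{\substack{x,c\in R\\ \fd\mid x+c^{2}\rt}}G(x/T^{2},c/T),
 \qquad
 \mathcal{R}(\fd,G)=\mathcal{A}(\fd,G)-g(\fd)X^{3/4}\int G .
\]

\begin{proposition}[linear sums]\label{typeI}
Fix a small $\eta>0$ and put $Q=X^{\eta}$.
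For any functions $G_{\fd}\in\cF(Q)$ supported in a fixed compact subset of $\cU$,
\[
 \sum_{\nm{\fd}\le X}|\mathcal{R}(\fd,G_{\fd})|^{2}\ll Q^{C}X^{3/4}.
\]
\end{proposition}

If $G_{\fd}\in\cF(1)$, then Cauchy's inequality gives
\begin{equation}\label{level}
 \sum_{\nm{\fd}\le X^{0.72}}|\mathcal{R}(\fd,G_{\fd})|\ll X^{0.74}.
\end{equation}

Fix a smooth function $\chi\colon\mathbb{R}\to[0,1]$ supported in $(-1,1/3)$ and equal to $1$ on $[0,0.3]$.
Writing $\log$ also for the function $\fn\mapsto\log\nm{\fn}$, put
\begin{gather*}
 \mu_{1}(\fd)=\mu(\fd)\chi\bigl(\log\nm{\fd}/L\bigr),\qquad
 \mu_{2}(\fd)=\mu(\fd)\chi\bigl(30\log\nm{\fd}/L\bigr),\\
 \nu=\mu_{1}*1,\qquad \Lambda^{\flat}=(\mu-\mu_{2})*\log .
\end{gather*}

\begin{proposition}[bilinear sums]\label{typeII}
Fix $\varepsilon>0$ and a nonnegative $u\in C_{c}^{\infty}(0,\infty)$.
Let $\beta$ be $\nu$ or $\Lambda^{\flat}$, let $\alpha(\fm)\ll L\tau(\fm)$,
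and let $X^{0.29}\le N\le X^{1/2-\varepsilon}$. Then
\[
 \sum_{\fm,\fn}\alpha(\fm)\beta(\fn)\,u(\nm{\fn}/N)\,a(\fm\fn)\ll X^{3/4}L^{-A}.
\]
\end{proposition}

The next lemma shows that all but one of the main terms which we meet are small.

\begin{lemma}\label{mobius}
We have
\[
 \sum_{\nm{\fk}\le X}\tau(\fk)\max_{X^{1/4}\le y\le X}
 \Bigl|\sum_{\nm{\fd}\le y}\mu(\fd)g(\fd\fk)\Bigr|\ll L^{-A}.
\]
\end{lemma}

\begin{proof}
Insert the definition of $g$. The terms with $|t|>L^{B}$ contribute at most
\[
 \sum_{|t|>L^{B}}|t|\sum_{t^{2}\mid\fn,\ \nm{\fn}\le X^{2}}\frac{\tau(\fn)^{2}}{\nm{\fn}}\ll L^{C-B}.
\]
For $|t|\le L^{B}$, the condition $t^{2}\mid\fd\fk$ says that $\fd$ is divisible by
an ideal $\fq$ of norm at most $L^{4B}$.
By Theorem \ref{SW} and the pole of $\zeta_{E}$,
the sum of $\mu(\fd)/\nm{\fd}$ over the multiples of $\fq$ of norm at most $y$
is smaller than any given power of $1/L$.
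\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Fix $0<\varepsilon<0.01$, and a smooth $u\ge0$ supported in $[1/2,2]$
such that $\sum_{M}u(y/M)=1$ for $y>0$, where $M$ runs over the integral powers of $2$.
We have $\nu*\Lambda=\mu_{1}*\log$.
Moreover $\nu(1)=1$, and $\nu(\fm)=0$ for $1<\nm{\fm}\le X^{0.3}$. Hence
\begin{gather*}
 \sum_{\fn}a(\fn)\Lambda(\fn)=\sum_{\fn}a(\fn)(\mu_{1}*\log)(\fn)-\sum_{M\ge X^{0.3}/2}\Sigma_{M},\\
 \Sigma_{M}=\sum_{\fm,\fl}\nu(\fm)\,u(\nm{\fm}/M)\,\Lambda(\fl)\,a(\fm\fl).
\end{gather*}
The prime ideal theorem gives $\sum\mu_{1}(\fd)/\nm{\fd}\ll L^{-A}$
and $-\sum\mu_{1}(\fd)\log\nm{\fd}/\nm{\fd}\to\kappa_{S}^{-1}$.
By \eqref{level}, the first sum on the right is therefore $(\kappa_{S}^{-1}\int W+o(1))X^{3/4}$.
There are $O(L)$ nonzero terms $\Sigma_{M}$, and we divide them into four ranges.

(1) Suppose that $M>X^{0.7}$.
Open the convolution $\nu=\mu_{1}*1$, and regard $u(\nm{\fm\fl}/M\nm{\fl})$ as a part of the weight.
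Then \eqref{level} applies to the moduli $\fd\fl$, whose norms are $O(X^{1/3+0.3})$.
For each $\fl$ the main term is a bounded multiple of
$X^{3/4}\Lambda(\fl)\sum_{\fd}\mu_{1}(\fd)g(\fd\fl)$.
Lemma \ref{mobius} and partial summation give $\Sigma_{M}\ll X^{3/4}L^{-A}$.

(2) Suppose that $X^{1/2+\varepsilon}<M\le X^{0.7}$. Write $\Lambda=\mu_{2}*\log+\Lambda^{\flat}$.
Proposition \ref{typeII} with $N=X/M$ bounds the contribution of $\Lambda^{\flat}$.
To the remaining part we apply \eqref{level}, with moduli $\fm\fd$ of norm at most $2X^{0.7+1/90}$.
The main term has the form
\[
 X^{3/4}\sum_{\fm,\fd}\nu(\fm)\,u(\nm{\fm}/M)\,\mu_{2}(\fd)\,g(\fm\fd)\,(I_{1}-I_{0}\log\nm{\fm\fd})
\]
with $I_{0}\ll1$ and $I_{1}\ll L$ independent of $\fm,\fd$.
Here $\nu(\fm)=-\sum_{\fd'\fj=\fm}(\mu-\mu_{1})(\fd')$, and only $\nm{\fd'}\ge X^{0.3}$ occur.
We sum over $\fd'$ first and use Lemma \ref{mobius} with $\fk=\fj\fd$.
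Again $\Sigma_{M}\ll X^{3/4}L^{-A}$.

(3) If $M<X^{1/2-\varepsilon}$, then $\Sigma_{M}\ll X^{3/4}L^{-A}$ by Proposition \ref{typeII} with $\beta=\nu$.

(4) Suppose that $X^{1/2-\varepsilon}\le M\le X^{1/2+\varepsilon}$.
We claim that $\Sigma_{M}\ll X^{3/4}/L$, with a constant independent of $\varepsilon$.
Proper prime powers $\fl$ contribute $O(X^{0.74+o(1)})$, by \eqref{level} and $g(\fl)\le\nm{\fl}^{-3/4}$.
For prime $\fl$, fix $\fm$ and apply Selberg's sieve of level $X^{0.1}$, using the primes not dividing $\fm\bar\fm$.
Since $g(\fm\fd)=g(\fm)/\nm{\fd}$ for squarefree $\fd$ prime to $\fm\bar\fm$, we obtain from \eqref{level}
\[
 \Sigma_{M}\ll X^{3/4}\sum_{M/2\le\nm{\fm}\le2M}|\nu(\fm)|\,g(\fm)
 \prod_{\fP\mid\fm}\bigl(1-\nm{\fP}^{-1}\bigr)^{-2}+X^{0.74+o(1)}.
\]
Write $\chi(y)=\int\hat\chi(t)e^{ity}\,dt$.
Then $\nu(\fm)=\int\hat\chi(t)\prod_{\fP\mid\fm}(1-\nm{\fP}^{it/L})\,dt$.
So the summand is at most $\nm{\fm}^{-1}\int|\hat\chi(t)|H_{t}(\fm)\,dt$, where $H_{t}$ is multiplicative and
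\[
 H_{t}(\fP)=\frac{\min(2,|t|\log\nm{\fP}/L)}{(1-\nm{\fP}^{-1})^{2}},
 \qquad H_{t}(\fP^{j})=H_{t}(\fP)\nm{\fP}^{j/4}\quad(j\ge2).
\]
Recall from \cite[Theorem III.3.5]{Tenenbaum} that
$\sum_{m\le y}h(m)\ll(y/\log y)\sum_{m\le y}h(m)/m$
for every multiplicative $h\ge0$ with $h(p)\ll1$ and $\sum_{p}\sum_{j\ge2}h(p^{j})p^{-j}\log p^{j}\ll1$.
For $h(m)=\sum_{\nm{\fm}=m}H_{t}(\fm)$ these conditions hold uniformly in $t$, and we get
\[
 \sum_{\nm{\fm}\le2M}H_{t}(\fm)
 \ll\frac{M}{L}\exp\Bigl(\sum_{\nm{\fP}\le X}\frac{H_{t}(\fP)}{\nm{\fP}}\Bigr)
 \ll\frac{M}{L}(2+|t|)^{2}.
\]
This proves the claim.

The fourth range contains $O(\varepsilon L)$ values of $M$, so it contributes $O(\varepsilon X^{3/4})$.
Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\section{Linear sums}

In this section we prove Proposition \ref{typeI}.
If $w\in R_{E}$ is primitive, then there are $z_{0}\in R_{E}$ and $\theta_{w}\in R$ with $wz_{0}=\theta_{w}+\rt$.
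It follows that $R/n(w)R\cong R_{E}/wR_{E}$,
and that $w\mid x+b\rt$ if and only if $x\equiv\theta_{w}b\pmod{n(w)}$.

\begin{lemma}[spacing of roots]\label{spacing}
Let $w$ run over balanced primitive elements with $\nm{w}\sim M$, and put $U=M^{1/2k}$.
For a fixed box $\mathcal{B}$, each translate of $U^{-2}\mathcal{B}$
contains $\theta_{w}/n(w)$ modulo $R$ for only $O(1)$ elements $w$.
\end{lemma}

\begin{proof}
Consider the linear forms $\ell=\re+j\im$ with $j=0,1,\dots,\#S$.
For a given point of $E_{S}^{\times}$ and a given place, at most one of them vanishes.
By compactness, we may divide the $w$ into $O(1)$ classes, in each of which
$\ell(\bar w)/U$ lies in a fixed compact subset of $F_{S}^{\times}$ for one such form $\ell$.
Since $\theta_{w}\bar w/n(w)=z_{0}-\rt/w$, we have
\[
 \frac{\theta_{w}}{n(w)}=\frac{\ell(z_{0})}{\ell(\bar w)}-\frac{\ell(\rt/w)}{\ell(\bar w)},
 \qquad
 \ell(\bar w)\im z_{0}-\ell(z_{0})\im\bar w=1 .
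\]
The last fraction lies in $U^{-2}$ times a fixed box, and $|\ell(\bar w)|\asymp M^{1/2}$.
By (F1), there are $O(1)$ possibilities for the reduced fraction $\ell(z_{0})/\ell(\bar w)$ modulo $R$.
Each leaves $O(1)$ choices for $\ell(\bar w)$, and then determines $\im\bar w$ modulo $\ell(\bar w)$.
By (F1) again, this leaves $O(1)$ choices for $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeI}]
Write $\fd=ewR_{E}$, where $e\in R$ and $w$ are balanced and $w$ is primitive, and put $n=n(w)$.
Define $e^{*}$ by the property that $e\mid c^{2}$ if and only if $e^{*}\mid c$.
Then $|e|^{1/2}\le|e^{*}|\le|e|$ and $g(\fd)=1/|ee^{*}n|$.
The condition $\fd\mid x+c^{2}\rt$ means that $e^{*}\mid c$ and $x\equiv\theta_{w}c^{2}\pmod{en}$.
Let $\tilde G_{\fd}$ be the Fourier transform of $G_{\fd}$ in the first variable.
Poisson summation in $x$ gives
\[
 \mathcal{A}(\fd,G_{\fd})=\frac{X^{1/2}}{|en|}\sum_{h\in R}\sum_{c\in e^{*}R}
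 \tilde G_{\fd}\Bigl(\frac{T^{2}h}{en},\frac{c}{T}\Bigr)\,
 \psi\Bigl(\frac{hc^{2}}{e}\cdot\frac{\theta_{w}}{n}\Bigr).
\]

For $h=0$ we apply Poisson summation in $c$.
By (F1), the sum over $c$ is $X^{1/4}|e^{*}|^{-1}\int G_{\fd}+O(Q^{C})$,
and the error is negligible unless $|e|\ge X^{1/4}Q^{-C}$.
This gives the main term. The sum of the squares of the errors is
\[
 \ll Q^{C}X\sum_{|e|\ge X^{1/4}Q^{-C}}\ \sum_{w}|en|^{-2}\ll Q^{C}X^{3/4}.
\]

For $h\ne0$, fix $e$ and a range $\nm{w}\sim M$, and put $U=M^{1/2k}$.
We may restrict $T^{2}h/eU^{2}$ to a box of radii $O(Q^{C})$.
Also $c\neq0$, and $c/T$ lies in a fixed box.
By (F1), the number of pairs $(h,c)$ is $\ll Q^{C}|e|MX^{-1/4}/|e^{*}|$.
The element $n/U^{2}$ lies in a fixed compact subset of $F_{S}^{\times}$.
So by (F2), the function $(\xi,y)\mapsto\tilde G_{\fd}(\xi U^{2}/n,y)$ is an integral of characters of $(\xi,y)$,
against a density which has a majorant of mass $O(Q^{C})$ independent of $w$.
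By Minkowski's inequality, we may therefore replace $\tilde G_{\fd}$ by bounded coefficients
depending only on $(h,c)$, at the cost of a factor $Q^{C}$.

The frequencies $hc^{2}/e$ are nonzero elements of $R$, and they lie in $U^{2}$ times a box of radii $O(Q^{C})$.
Each occurs $X^{o(1)}$ times.
By Lemma \ref{spacing} and (F3), the sum over $w$ of the squares of these terms is
\[
 \ll Q^{C}\cdot\frac{X}{|e|^{2}M^{2}}\cdot M\cdot\frac{|e|M}{X^{1/4}|e^{*}|}
 =\frac{Q^{C}X^{3/4}}{|ee^{*}|}.
\]
Summing over $e$ and $M$ proves the proposition.
\end{proof}

\section{Sums of Jacobi symbols}

Let $X^{1/4}\le N\le X$ and $Y=N^{1/2k}$, and fix a compact set $\mathcal{K}\subset E_{S}^{\times}$.
Let $\cZ$ be the set of primitive $z\in R_{E}$ with $z/Y\in\mathcal{K}$.
Then $\#\cZ\ll N$, and $\re z\ne0$ on $\cZ$ when $X$ is large.

For $r\ne0$ let $(\frac{s}{r})$ be the Jacobi symbol of $R$.
Let $(\ ,\ )_{S}$ be the product of the quadratic Hilbert symbols at the places in $S$.
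It depends only on the classes of its arguments in the finite group $F_{S}^{\times}/F_{S}^{\times2}$,
which we call \emph{square classes}.
Quadratic reciprocity states that $(\frac{s}{r})(\frac{r}{s})=(r,s)_{S}$ for nonzero coprime $r,s$.
Following \cite{FI}, put
\[
 [z]=\jac{s}{r}\qquad(z=r+s\rt),
\]
and $[z]=0$ if $r=0$. This symbol vanishes unless $z$ is primitive.

For $z_{i}=r_{i}+s_{i}\rt$ put $\Delta=\Delta(z_{1},z_{2})=r_{1}s_{2}-r_{2}s_{1}$.
If $z_{1},z_{2}$ are primitive, then $d\mid\Delta$ if and only if
\[
 z_{2}\equiv\lambda z_{1}\pmod d
\]
for a unique $\lambda=\lambda(z_{1},z_{2})\in(R/d)^{\times}$.
Since $z_{1}$ and $\Delta$ determine $z_{2}$ modulo $Rz_{1}$,
\begin{equation}\label{row}
 \text{for given $z_{1}\in\cZ$ and $\Delta\in R$, there are $O(1)$ possible $z_{2}\in\cZ$.}
\end{equation}
For a function $b$ on $\cZ$ define
\[
 B_{d}(b)=\sum_{\substack{z_{1},z_{2}\in\cZ\\ d\mid\Delta}}b(z_{1})\overline{b(z_{2})}\jac{\lambda}{d},
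 \qquad
 \cN(D)=\sup_{\nm{b}_{2}=1}\ \sum_{|d|\sim D}B_{d}(b).
\]
Choose a representative $z_{P}\in(R/d)^{2}$ of each $P\in\mathbb{P}^{1}(R/d)$. Then
\begin{equation}\label{positive}
 B_{d}(b)=\sum_{P}|b_{P}|^{2},\qquad
 b_{P}=\sum_{t\in(R/d)^{\times}}\jac{t}{d}\sum_{z\equiv tz_{P}\ (d)}b(z).
\end{equation}
In particular $B_{d}$ is positive semidefinite. In this section we prove the following two propositions.

\begin{proposition}\label{operator}
For $1\le D\le N$ we have
$\cN(D)\ll ND^{-1/3}+N^{0.99}+X^{o(1)}D^{1/3}N^{2/3}$.
\end{proposition}

\begin{proposition}\label{oscillation}
Let $\beta$ be $\nu$ or $\Lambda^{\flat}$. Let $e,q\in R$ be nonzero, let $z_{0}\in R_{E}$,
and let $G$ be supported in $\mathcal{K}$.
\begin{enumerate}
\item If $|e|,|q|\le L^{B}$ and $G\in\cF(1)$, then
\[
 \sum_{z\in\cZ,\ z\equiv z_{0}\ (q)}\beta(ez)G(z/Y)\ll NL^{-A}.
\]
\item There is $\eta_{0}>0$, depending only on $F,\delta,S$, with the following property.
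If $|e|,|q|\le X^{\eta_{0}}$ and $G\in\cF(X^{\eta_{0}})$, then for every square class $\sigma$,
\[
 \sum_{z\equiv z_{0}\ (q),\ \re z\in\sigma}\beta(ez)[z]G(z/Y)\ll NX^{-\eta_{0}}.
\]
\end{enumerate}
\end{proposition}

We begin with two identities.

\begin{lemma}[reciprocity]\label{kubota}
If $z_{1},z_{2}$ are primitive and $r_{1}r_{2}\Delta\ne0$, then
\[
 \jac{\lambda}{\Delta}=[z_{1}][z_{2}]\,(r_{1}r_{2},\Delta)_{S}\,(r_{1},-r_{2})_{S}.
\]
\end{lemma}

\begin{proof}
Let $\fp\notin S$. Let $\epsilon_{\fp}$ be the factor at $\fp$ of $(\frac{\lambda}{\Delta})[z_{1}][z_{2}]$,
and write $(\ ,\ )$ for the Hilbert symbol at $\fp$, which is tame.
By the product formula, it suffices to show that $\epsilon_{\fp}=(r_{1}r_{2},\Delta)(r_{1},-r_{2})$.

If $\fp\nmid r_{1}r_{2}$, this holds because $\lambda\equiv r_{2}/r_{1}\pmod\fp$ when $\fp\mid\Delta$.
If $\fp$ divides $r_{1}$ only, then $\Delta\equiv-r_{2}s_{1}$ is a unit at $\fp$, and both sides equal $(r_{1},s_{1})$.
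If $\fp$ divides $r_{2}$ only, then $\Delta\equiv r_{1}s_{2}$, and both sides equal $(r_{2},s_{2})$.
If $\fp$ divides both, then $s_{1},s_{2}$ are units at $\fp$ and $\lambda\equiv s_{2}/s_{1}$, so that
$\epsilon_{\fp}=(s_{1}s_{2},\Delta)(r_{1},s_{1})(r_{2},s_{2})$.
The Steinberg relation $(r_{1}s_{2}/\Delta,-r_{2}s_{1}/\Delta)=1$ gives
\[
 (r_{1}r_{2}s_{1}s_{2},\Delta)=(r_{1}s_{2},-r_{2}s_{1})=(r_{1},-r_{2})(r_{1},s_{1})(r_{2},s_{2}),
\]
which is the required equality.
\end{proof}

\begin{lemma}[twisted multiplicativity]\label{twisted}
Let $w=r'+s'\rt$ and $z=r+s\rt$ lie in $R_{E}$, and write $wz=x+y\rt$. If $rr'xy\neq0$, then
\[
 [wz]=(r',-r)_{S}\,\bigl(rr'x\,n(w),y\bigr)_{S}\;[\bar w]\jac{s'}{n(w)}\;[z]\;\jac{z}{\bar w}_{E},
\]
where the last factor is the Jacobi symbol of $R_{E}$.
\end{lemma}

\begin{proof}
Both sides vanish unless $w$ and $z$ are primitive.
If they are primitive but $wz$ is not, then $z$ and $\bar w$ have a common prime factor, and again both sides vanish.
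So let $wz$ be primitive.
We have $\Delta(\bar w,z)=y$. Thus $z\equiv\lambda\bar w$ and $x\equiv\lambda n(w)\pmod y$.
Quadratic reciprocity gives
\[
 [wz]=(x,y)_{S}\jac{\lambda}{y}\jac{n(w)}{y}=\bigl(x\,n(w),y\bigr)_{S}\jac{\lambda}{y}\jac{y}{n(w)}.
\]
Choose $t\in R$ with $z\equiv t\pmod{\bar w}$. Then $y\equiv ts'\pmod{n(w)}$.
Moreover $(\frac{t}{n(w)})=(\frac{z}{\bar w})_{E}$, because $R/n(w)R\cong R_{E}/\bar wR_{E}$.
It remains to apply Lemma \ref{kubota} to $(\frac{\lambda}{y})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{operator}]
There are three steps, as in \cite[\S\S11--14]{FI}.

\emph{Step 1: small moduli.} We show that
\begin{equation}\label{small}
 \cN(D)\ll D^{o(1)}\bigl(ND^{-1/2}+DN^{1/2}+D^{2}\bigr).
\end{equation}
Identify $R_{E}$ with $R^{2}$, and put $\hat b(\xi)=\sum_{z}b(z)\psi(\xi\cdot z)$. Then
\[
 B_{d}(b)=\frac{1}{|d|^{2}}\sum_{\xi\in d^{-1}R^{2}/R^{2}}\overline{\hat b(\xi)}
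 \sum_{\lambda\in(R/d)^{\times}}\jac{\lambda}{d}\hat b(\lambda\xi).
\]
If $\xi$ has exact denominator $q$, then the inner sum vanishes
unless $q$ is divisible by every prime which divides $d$ to an odd power.
For given $q$, the number of such multiples $d$ of $q$ with $|d|\sim D$ is $O(\tau(q)(D/|q|)^{1/2})$. Hence
\begin{equation}\label{fourier}
 \sum_{|d|\sim D}B_{d}(b)\ll D^{o(1)}\max_{1\le H\le2D}\ (DH)^{-1/2}\sum_{\xi}|\hat b(\xi)|^{2},
\end{equation}
where $\xi$ runs over the points of $F^{2}/R^{2}$ with exact denominator of norm $\sim H$.

We count such points $\xi=(\xi_{1},\xi_{2})$ in a product of two boxes of volume $\asymp N^{-1/2}$.
Suppose that $\xi_{1}$ has exact denominator $q_{1}$ with $|q_{1}|\sim H_{1}\ll H$.
By (F1) there are $O(1+H_{1}^{2}N^{-1/2})$ choices for $\xi_{1}$.
Then $q_{1}\xi_{2}$ lies in a box of volume $O(H_{1}N^{-1/2})$ and has a denominator of norm $O(H/H_{1})$.
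So there are $O(1+H^{2}H_{1}^{-1}N^{-1/2})$ choices for $\xi_{2}$.
Summing over dyadic $H_{1}$, we find $\ll H^{o(1)}(1+H^{2}N^{-1/2}+H^{3}N^{-1})$ points.
By (F3), the last sum in \eqref{fourier} is $\ll H^{o(1)}(N+H^{2}N^{1/2}+H^{3})\nm{b}_{2}^{2}$.
This gives \eqref{small}.

\emph{Step 2: flipping the moduli.} We show that
\begin{equation}\label{flip}
 \cN(D)\ll X^{o(1)}\bigl(D^{1/3}N^{2/3}+N^{3/2}D^{-1}+N^{2}D^{-2}\bigr)\qquad(D\le N).
\end{equation}
Let $\nm{b}_{2}=1$. By positivity, we may replace the condition $|d|\sim D$
by a smooth majorant $u(|d|/D)$ with $u\in C_{c}^{\infty}(0,\infty)$.
The pairs with $\Delta=0$ contribute $O(D)$, by \eqref{row}.
For the other pairs write $\Delta R=djR$, so that
$(\frac{\lambda}{d})=(\frac{\lambda}{\Delta})(\frac{\lambda}{j})$.
We must bound
\[
 \Sigma(H)=\sum_{|j|\sim H}\ \sum_{\Delta\ne0,\ j\mid\Delta}b(z_{1})\overline{b(z_{2})}
 \jac{\lambda}{j}\jac{\lambda}{\Delta}u\Bigl(\frac{|\Delta|}{|j|D}\Bigr)
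 \qquad(1\le H\ll N/D).
\]
Only $X^{o(1)}DH$ values of $\Delta$ occur here.
So \eqref{row} and Schur's test give $\Sigma(H)\ll X^{o(1)}DH$.

We claim that also $\Sigma(H)\ll X^{o(1)}\cN(H)$.
Fix the square classes of $r_{1}$ and $r_{2}$.
Apply Lemma \ref{kubota}, and write $u(y)=\int\tilde u(t)y^{it}\,dt$.
Put $x_{i}=s_{i}/r_{i}$, so that $\Delta=r_{1}r_{2}(x_{2}-x_{1})$.
Apart from unimodular factors depending on only one of $z_{1},z_{2},j$,
the product of the last two factors in $\Sigma(H)$ is replaced by $\omega(x_{2}-x_{1})$,
where $\omega(x)=|x|^{it}(r_{1}r_{2},x)_{S}$.
By the product formula, $X^{-C}\le|x_{2}-x_{1}|_{v}\le X^{C}$ for all $v\in S$ when $\Delta\ne0$.
Cover this range by a smooth dyadic partition of unity at each place.
This cuts $\omega$ into $O(L^{C})$ pieces, each of which vanishes at $0$,
so the condition $\Delta\ne0$ may be dropped.
The $L^{1}$-norm of a Fourier transform is invariant under dilation.
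Hence the transform of each piece has $L^{1}$-norm $O((1+|t|)^{C})$.
Fourier inversion now separates $z_{1}$ from $z_{2}$,
and Cauchy's inequality for the semidefinite forms $B_{j}$ proves the claim.

Since $\min(DH,NH^{-1/2})\le D^{1/3}N^{2/3}$, these two bounds and \eqref{small} give \eqref{flip}.

\emph{Step 3: enlarging the moduli.}
Let $|m|\le X$. Above each point $P$ of $\mathbb{P}^{1}(R/d)$ there are at most $X^{o(1)}|m|^{2}$
points $P'$ of $\mathbb{P}^{1}(R/dm^{2})$.
Since $(\frac{t}{dm^{2}})=(\frac{t}{d})$ for units $t$ modulo $dm^{2}$,
we have $b_{P}=\sum_{P'}\pm b_{P'}$ in \eqref{positive}.
Hence $B_{d}(b)\ll X^{o(1)}|m|^{2}B_{dm^{2}}(b)$.
Averaging over $|m|\sim M$ with $M$ large, we get
\[
 \cN(D)\ll X^{o(1)}M\max_{D'\asymp DM^{2}}\cN(D').
\]
For $N^{0.48}\le D\le N^{0.58}$ take $DM^{2}=N^{0.6}$.
Then \eqref{flip} gives $\cN(D)\ll X^{o(1)}N^{0.06+0.9}$.
For smaller $D$ we use \eqref{small}, and for larger $D$ we use \eqref{flip}.
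\end{proof}

For Proposition \ref{oscillation} we need two character sum estimates.
The second is proved by the method of Heilbronn \cite{Heilbronn}, as in \cite{FI,FIMR}.

\begin{lemma}\label{characters}
\begin{enumerate}
\item Let $V$ be a fixed positive power of $X$. If $|q|\le V$ and $G\in\cF(V)$, then
$\sum_{z\equiv z_{0}\ (q)}[z]G(z/Y)\ll V^{C}N^{3/4}$.
\item Let $M_{1},M_{2}\ll X$, and suppose that both exceed a fixed positive power of $X$.
Let $w/M_{1}^{1/2k}$ and $z/M_{2}^{1/2k}$ range over fixed compact subsets of $E_{S}^{\times}$.
For coefficients $\alpha,\gamma\ll X^{o(1)}$,
\[
 \sum_{w,z\in R_{E}}\alpha(w)\gamma(z)\jac{z}{w}_{E}\ll X^{o(1)}M_{1}M_{2}\min(M_{1},M_{2})^{-1/6}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $r=\re z\ne0$, for which there are $O(N^{1/2})$ choices.
Let $r_{0}$ be the product of the primes which divide $r$ to an odd power and do not divide $q$.
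There are $X^{o(1)}N^{1/4}$ values of $r$ for which this product is empty, and we estimate their contribution trivially.
For the other values, $(\frac{s}{r})$ is a constant multiple of $(\frac{s}{r_{0}})1_{(s,r)=1}$ on the given class of $s$.
We remove the coprimality condition by M\"obius inversion over divisors $t$ of $r$ prime to $r_{0}$,
and apply Poisson summation modulo $r_{0}\operatorname{lcm}(q,t)$.
The complete sums are Gauss sums of size at most $|r_{0}|^{1/2}$, and they vanish at the frequency $0$.
By (F1), the sum over $s$ is $\ll V^{C}|r_{0}|^{1/2}\ll V^{C}N^{1/4}$.

(2) By quadratic reciprocity in $E$, we may assume that $M_{1}\le M_{2}$. Call the sum $\Sigma$.
H\"older's inequality gives
$|\Sigma|^{3}\ll X^{o(1)}M_{1}^{2}\,|\sum_{w,z'}\alpha'(w)\gamma'(z')(\frac{z'}{w})_{E}|$,
where $z'$ runs over products of three elements $z$, and $\alpha',\gamma'\ll X^{o(1)}$.
By Cauchy's inequality with a majorant $G\in\cF(1)$,
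\[
 |\Sigma|^{6}\ll X^{o(1)}M_{1}^{4}M_{2}^{3}\sum_{w,w'}
 \Bigl|\sum_{z'}G\bigl(z'/M_{2}^{3/2k}\bigr)\jac{z'}{ww'}_{E}\Bigr|.
\]
Since $\nm{ww'}\ll M_{2}^{2}$, Poisson summation shows that the inner sum is negligible
unless $ww'$ generates the square of an ideal.
There are $X^{o(1)}M_{1}$ such pairs. Thus $|\Sigma|^{6}\ll X^{o(1)}M_{1}^{5}M_{2}^{6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oscillation}]
(1) Let $X^{1/100}\ll Y_{1}^{2k}\le X^{2}$ and $|q_{1}|\le L^{O(1)}$,
and let $G_{1}\in\cF(1)$ be supported in a fixed compact subset of $E_{S}^{\times}$. We first note that
\begin{equation}\label{SWbox}
 \sum_{z\equiv z_{1}\ (q_{1})}\mu(z)G_{1}(z/Y_{1})\ll Y_{1}^{2k}L^{-A}.
\end{equation}
Indeed, after taking out the greatest common divisor of $z_{1}$ and $q_{1}$, it is enough to treat reduced classes.
Sum the weight over the generators of each ideal,
and apply Fourier inversion on $(E_{S}^{\times}\times(R_{E}/q_{1})^{\times})/R_{E}^{\times}$.
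The characters of this group are Hecke characters.
Those which occur have bounded conductor at $S$,
and their coefficients decay rapidly in the archimedean parameters.
So \eqref{SWbox} follows from Theorem \ref{SW}.

Now detect the primitivity of $z$ by $\sum_{m\mid z}\mu(m)$, where $m$ runs over ideals of $R$.
Since $\beta(ez)\ll L\tau(eR_{E})\tau(zR_{E})$,
the terms with $|m|>L^{B'}$ contribute $O(NL^{-A})$ if $B'$ is large.
On the range of summation, $\nu=-(\mu-\mu_{1})*1$ and $\Lambda^{\flat}=(\mu-\mu_{2})*\log$.
In both convolutions the first variable has norm at least $X^{1/100}$.
Fix $m$ and a balanced generator of the second variable.
The remaining sum consists of $L^{O(1)}$ sums \eqref{SWbox}, and the assertion follows.

(2) Put $V=X^{2\eta_{0}}$ and $U=X^{\eta_{1}}$, where $\eta_{1}$ is small and $\eta_{0}$ is much smaller.
By a smooth cutoff, we may assume that both coordinates have absolute value at least $1/V$ at every $v\in S$
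on the support of $G$. By (F1) this costs $X^{o(1)}N/V$.
The condition $\re z\in\sigma$ can then be absorbed into $G$, and $G\in\cF(V^{C})$.

By Fourier inversion for $\chi$, we may replace $\beta$ by $(\mu\nm{\cdot}^{it})*\log^{j}$
with $j\in\{0,1\}$ and $|t|\le V$.
Let the subscripts $\le$ and $>$ denote restriction to norms $\le U$ and $>U$.
We insert Vaughan's identity
\[
 \mu=2\mu_{\le}-\mu_{\le}*\mu_{\le}*1+\mu_{>}*\mu_{>}*1 .
\]
The middle term produces two smooth factors $\gamma_{1}=\nm{\cdot}^{it}$ and $\gamma_{2}=\log^{j}$, for which we use
\[
 \gamma_{1}*\gamma_{2}=\gamma_{1,\le}*\gamma_{2}+\gamma_{1}*\gamma_{2,\le}
 +\gamma_{1,>}*\gamma_{2,>}-\gamma_{1,\le}*\gamma_{2,\le}.
\]
The last term does not contribute, because $U^{4}=o(N)$.
So we are left with $O(1)$ convolutions $\alpha*\gamma$, with $\alpha,\gamma\ll X^{o(1)}$, of two kinds:
\begin{enumerate}
\item[(a)] $\alpha$ is supported on norms at most $U^{3}$, and $\gamma$ is $\gamma_{1}$ or $\gamma_{2}$;
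\item[(b)] both $\alpha$ and $\gamma$ are supported on norms greater than $U$.
\end{enumerate}
The factor $e$ does not disturb this structure, since
\[
 (\alpha*\gamma)(e\fn)=\sum_{\fe_{1}\fe_{2}=eR_{E}}\ \sum_{\substack{\fn_{1}\fn_{2}=\fn\\(\fn_{1},\fe_{2})=1}}
 \alpha(\fe_{1}\fn_{1})\gamma(\fe_{2}\fn_{2}).
\]
Let $w$ be a balanced generator of $\fn_{1}$.

In case (a), fix $w$ and absorb $\gamma$ into $G$.
The condition $w\mid z$ is a union of classes modulo $n(w)$.
So Lemma \ref{characters} (1) gives the bound $(UV)^{C}N^{3/4}$.

In case (b), write $z=wz'$ and divide $\nm{w}$ into dyadic ranges.
Both $\nm{w}$ and $\nm{z'}$ are at least $U/V$.
Fix $w$ and $z'$ modulo $q$, and fix the square classes of $\re w$, $\re z'$ and $n(w)$.
The Hilbert symbols in Lemma \ref{twisted} then depend only on the square classes of the coordinates of $wz'$,
so they can be absorbed into $G$.
We separate $w$ from $z'$ in $G(wz'/Y)$ by (F2).
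Lemma \ref{characters} (2) gives the bound $V^{C}U^{-1/6}N$.

Choosing first $\eta_{1}$ and then $\eta_{0}$ sufficiently small, we obtain the assertion.
\end{proof}

\section{Bilinear sums}

In this section we prove Proposition \ref{typeII}. We keep the notation of \S4.
Fix a nonnegative $\Psi\in\cF(1)$ supported in $\mathcal{K}$.
The main step is the following estimate.

\begin{proposition}\label{dispersion}
Let $X^{0.28}\le N\le X^{1/2-\varepsilon}$ and $|e|\le L^{B}$, and let $\beta$ be $\nu$ or $\Lambda^{\flat}$. Then
\[
 \mathcal{D}=\sum_{w\in R_{E}}\Bigl(\sum_{z\in\cZ}\beta(ez)\Psi(z/Y)a(wz)\Bigr)^{2}\ll X^{1/2}NL^{-A}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{typeII}, assuming Proposition \ref{dispersion}]
Write $\fn=ezR_{E}$ with $e\in R$ and $z$ primitive. We first discard large $e$.
By (F1), the sum of $a(\fk)$ over all $\fk$ divisible by some $e$ with $|e|>L^{B}$ is
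\[
 \ll X^{1/4}+\sum_{|e|>L^{B}}\frac{X^{3/4}}{|ee^{*}|}\ll X^{3/4}L^{-B/2}.
\]
Every ideal $\fk$ has a divisor $\fd$ with $\nm{\fd}\le\nm{\fk}^{1/2}$ and $\tau(\fk)\le2\tau(\fd)^{3}$.
Hence \eqref{level} gives $\sum\tau(\fk)^{6}a(\fk)\ll X^{3/4}L^{C}$.
By Cauchy's inequality, the terms with $|e|>L^{B}$ contribute $O(X^{3/4}L^{C-B/4})$.

Now fix $e$ with $|e|\le L^{B}$, and put $Y^{2k}=N/|e|^{2}$.
By the unit theorem, we can choose $\mathcal{K}$ and $\Psi$ so that
$\sum_{\epsilon\in R_{E}^{\times}}\Psi(\epsilon z)=u(\nm{z})$ on $E_{S}^{\times}$.
The contribution of $e$ is then
\[
 \sum_{\fm}\alpha(\fm)\sum_{wR_{E}=e\fm}\ \sum_{z\in\cZ}\beta(ez)\Psi(z/Y)a(wz).
\]
Here $\nm{\fm}\ll X/N$, and only $O(1)$ generators $w$ contribute for each $\fm$.
By Cauchy's inequality this sum is $\ll(L^{C}\mathcal{D}X/N)^{1/2}$, which suffices.
\end{proof}

Put $Q=X^{\eta}$, where $\eta>0$ is sufficiently small in terms of $\varepsilon$ and $\eta_{0}$.
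Expanding the square in $\mathcal{D}$, we are led to
\[
 \mathcal{C}(z_{1},z_{2})=\sum_{w\in R_{E}}a(wz_{1})a(wz_{2}).
\]
Write $z_{i}'=z_{i}/Y$ and $\Delta'=\Delta/Y^{2}$.
Let $K=K(\Delta')\in[0,1]$ be a product of cutoffs at the places of $S$, smooth at scale $1/Q$.
We take $K=0$ if $\min_{v}|\Delta'|_{v}<1/Q$, and $K=1$ if $\min_{v}|\Delta'|_{v}\ge2/Q$.

\begin{lemma}[nearly parallel pairs]\label{parallel}
We have
\[
 \sum_{z_{1},z_{2}\in\cZ}(1-K)\Psi(z_{1}')\Psi(z_{2}')\,\mathcal{C}(z_{1},z_{2})\ll X^{1/2}N/Q.
\]
\end{lemma}

\begin{proof}
All terms are nonnegative, so we may drop the primitivity of $z_{1}$ and $z_{2}$.
Only $\nm{w}\asymp X/N$ occur, with $O(1)$ generators of each ideal $\fd=wR_{E}$.
For fixed $w$ and $z_{1}$, the sum $\sum_{z_{2}}(1-K)\Psi(z_{2}')a(wz_{2})$ equals $\mathcal{A}(\fd,G)$
for some $G\in\cF(Q^{C})$ supported in the support of $W$, with $\int G\ll1/Q$.
Let $G_{\fd}$ be the one among these functions which gives the largest sum.
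The sum in the lemma is then
\[
 \ll\sum_{\nm{\fd}\asymp X/N}\bigl(g(\fd)X^{3/4}+|\mathcal{R}(\fd,W)|\bigr)
 \bigl(g(\fd)X^{3/4}Q^{-1}+|\mathcal{R}(\fd,G_{\fd})|\bigr).
\]
In this range $\sum g(\fd)^{2}\ll N/X$.
Proposition \ref{typeI} therefore gives the bound $X^{1/2}N/Q+Q^{C}(X^{5/8}N^{1/2}+X^{3/4})$.
This is sufficient, because $N\ge X^{0.28}$.
\end{proof}

Let $W^{\flat}$ be the density of the image of the measure $W(x,y)\,dx\,dy$ under $(x,y)\mapsto x+y^{2}\rt$.
This map is a local isomorphism on $\cU$.
So $W^{\flat}\in\cF(1)$, and it has compact support in $E_{S}^{\times}$. Put
\[
 J(z_{1},z_{2})=\int_{E_{S}}W^{\flat}(wz_{1}')W^{\flat}(wz_{2}')\,dw,
 \qquad
 \rho(z_{1},z_{2})=\sum_{d\mid\Delta}\frac{\varphi(d)}{|d|}\jac{\lambda}{d}.
\]

\begin{lemma}[transverse pairs]\label{transverse}
We have
\[
 \sum_{z_{1},z_{2}\in\cZ,\ K\ne0}
 \Bigl|\mathcal{C}(z_{1},z_{2})-\frac{X^{1/2}}{N}J(z_{1},z_{2})\rho(z_{1},z_{2})\Bigr|\ll Q^{C}N^{2}.
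\]
\end{lemma}

\begin{proof}
The map $w\mapsto(\im wz_{1},\im wz_{2})$ has determinant $-\Delta$.
So it maps $R_{E}$ bijectively onto the lattice
$\Gamma=\{(b_{1},b_{2})\in R^{2}: b_{2}\equiv\lambda b_{1}\ (\Delta)\}$, which has index $|\Delta|$. Hence
\[
 \mathcal{C}(z_{1},z_{2})=\sum_{c_{2}^{2}\equiv\lambda c_{1}^{2}\ (\Delta)}G(c_{1}/T,c_{2}/T),
 \qquad G(y_{1},y_{2})=\prod_{i=1}^{2}W(\re w'z_{i}',\,y_{i}),
\]
where $w'\in E_{S}$ is determined by $\im w'z_{i}'=y_{i}^{2}$.
Since $K\ne0$, we have $G\in\cF(Q^{C})$.
A change of variables gives $\int G=|\Delta'|J$. By Poisson summation,
\[
 \mathcal{C}(z_{1},z_{2})=\frac{X^{1/2}}{|\Delta|^{2}}\sum_{h\in R^{2}}\hat G\Bigl(\frac{Th}{\Delta}\Bigr)\mathcal{G}_{\lambda}(h),
 \qquad
 \mathcal{G}_{\lambda}(h)=\sum_{\substack{c\in(R/\Delta)^{2}\\ c_{2}^{2}\equiv\lambda c_{1}^{2}}}
 \psi\Bigl(\frac{h\cdot c}{\Delta}\Bigr).
\]
Let $|\fp|^{j}\rho_{j}$ be the number of solutions of $c_{2}^{2}\equiv\lambda c_{1}^{2}$ modulo $\fp^{j}$.
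Separating the solutions with $\fp\mid c_{1}$, we find
\[
 \rho_{0}=1,\quad \rho_{1}=1+\Bigl(1-\frac{1}{|\fp|}\Bigr)\jac{\lambda}{\fp},\quad
 \rho_{j}=\rho_{j-2}+\Bigl(1-\frac{1}{|\fp|}\Bigr)\Bigl(1+\jac{\lambda}{\fp}\Bigr).
\]
Thus $\mathcal{G}_{\lambda}(0)=|\Delta|\rho(z_{1},z_{2})$, and $h=0$ gives the stated main term.

Let $h\ne0$. The set of solutions $c$ is stable under multiplication by $(R/\Delta)^{\times}$.
Averaging over this group produces Ramanujan sums, whence
\[
 |\mathcal{G}_{\lambda}(h)|\le\frac{1}{\varphi(\Delta)}\sum_{c_{2}^{2}\equiv\lambda c_{1}^{2}}|\gcd(h\cdot c,\Delta)|.
\]
Let $\Delta_{0}^{2}$ be the largest square dividing $\Delta$.
A given $c$ with $\gcd(c_{1},c_{2},\Delta)=t$ is a solution
for at most $|\gcd(t^{2},\Delta)|\le|t\Delta_{0}|$ values of $\lambda$. Moreover
\[
 \sum_{c\in(R/\Delta)^{2},\ t\mid c}|\gcd(h\cdot c,\Delta)|
 \le|t|\,|\Delta/t|^{2}\,\tau(\Delta)\,|\gcd(h_{1},h_{2},\Delta)|.
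\]
Summing over $t\mid\Delta$, we obtain
\[
 \sum_{\lambda\in(R/\Delta)^{\times}}|\mathcal{G}_{\lambda}(h)|
 \ll X^{o(1)}|\Delta\Delta_{0}|\,|\gcd(h_{1},h_{2},\Delta)|.
\]
We may restrict each $h_{i}$ to a box of volume $H=Q^{C}NX^{-1/4}$ centred at $0$.
By (F1), the sum of $|\gcd(h_{1},h_{2},\Delta)|$ over these $h\ne0$ is $O(\tau(\Delta)H^{2})$,
and the sum of $|\Delta_{0}|$ over all $\Delta$ which occur is $O(NL)$.

Finally, each $(\Delta,\lambda)$ comes from $O(Q^{C})$ pairs $(z_{1},z_{2})$.
Indeed, $(r_{1},r_{2})$ and $(s_{1},s_{2})$ form a basis of $\Gamma$,
and two such bases differ by a matrix in $\mathrm{SL}_{2}(R)$ whose entries are $O(Q)$ at every place of $S$.
Since $|\Delta|\ge NQ^{-C}$, the terms with $h\neq0$ contribute in total
\[
 \ll Q^{C}\cdot\frac{X^{1/2}}{N^{2}}\cdot N\cdot N\cdot H^{2}\ll Q^{C}N^{2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{dispersion}]
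Apply Lemmas \ref{parallel} and \ref{transverse}.
Since $N\le X^{1/2-\varepsilon}$ and $\beta\ll X^{o(1)}$, both errors are $O(X^{1/2+o(1)}N/Q)$.
By \eqref{row} and (F1), there are $O(N^{2}/Q)$ pairs with $\Delta\ne0$ and $K\ne1$.
So in the main term we may replace $K$ by the condition $\Delta\ne0$.
By the definition of $J$, it remains to prove that
\begin{equation}\label{goal}
 \sum_{\substack{z_{1},z_{2}\in\cZ\\ \Delta\neq0}}b(z_{1})b(z_{2})
 \sum_{d\mid\Delta}\frac{\varphi(d)}{|d|}\jac{\lambda}{d}\ll N^{2}L^{-A},
\end{equation}
where $b(z)=\beta(ez)\Psi(z/Y)W^{\flat}(wz/Y)$, uniformly for $w$ in a compact subset of $E_{S}^{\times}$.
Note that $\nm{b}_{2}^{2}\ll NL^{O_{B}(1)}$.
Let $u_{0}\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
We split \eqref{goal} by the weights $u_{0}(Q|d|/N)$ and $1-u_{0}(Q|d|/N)$.

In the first part we restore the pairs with $\Delta=0$, at a cost of $O(\nm{b}_{2}^{2}N/Q)$.
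By positivity, the result is at most $\sum_{|d|\le2N/Q}B_{d}(b)$.
By Proposition \ref{operator}, the moduli with $|d|>L^{B'}$ contribute
\[
 \ll\bigl(L^{-B'/3}+LN^{-0.01}+X^{o(1)}Q^{-1/3}\bigr)N\nm{b}_{2}^{2},
\]
which is $O(N^{2}L^{-A})$ if $B'$ is large.
For $|d|\le L^{B'}$ we apply Proposition \ref{oscillation} (1) to each residue class in \eqref{positive},
and obtain the same bound.

In the second part write $\Delta R=djR$. Then $|j|\ll Q$.
Also $|\Delta'|\ge1/Q$, and hence $|\Delta'|_{v}\gg1/Q$ for every $v\in S$. We have
\[
 \frac{\varphi(d)}{|d|}\jac{\lambda}{d}=\jac{\lambda}{\Delta}\jac{\lambda}{j}\sum_{m:\ jm\mid\Delta}\frac{\mu(m)}{|m|}.
\]
The terms with $|m|>Q$ contribute $O(X^{o(1)}N^{2}/Q)$.
For the other terms, fix $j$, $m$, $z_{2}$, the class of $z_{1}$ modulo $jm$, and the square class of $r_{1}$.
This determines $(\frac{\lambda}{j})$ and whether $jm\mid\Delta$.
By Lemma \ref{kubota}, the sum over $z_{1}$ is, up to sign,
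\[
 \sum_{z_{1}}b(z_{1})[z_{1}]\,(r_{1}r_{2},\Delta')_{S}\,\bigl(1-u_{0}(Q|\Delta'|/|j|)\bigr).
\]
This is a sum as in Proposition \ref{oscillation} (2), with a weight in $\cF(Q^{C})$.
So these terms contribute $O(Q^{C}N^{2}X^{-\eta_{0}})$ in total.
As $\eta$ is small in terms of $\eta_{0}$, this proves \eqref{goal}.
\end{proof}

\section{Proof of the main theorem}

Propositions \ref{typeI} and \ref{typeII} are now proved, and hence so is Proposition \ref{smooth}.

\begin{proof}[Proof of Theorem \ref{mainS}]
Put $z=x+y^{2}\rt$.
By (F1), each nonzero ideal $zR_{E}$ comes from $L^{O(1)}$ of the pairs $(x,y)$ in the sum.
We have $\Lambda_{R}(n(z))=\Lambda(zR_{E})$ unless $n(z)R$ is a proper power of a prime,
and the latter happens for $O(X^{1/2}L^{C})$ pairs.
So we may replace $\Lambda_{R}(x^{2}-\delta y^{4})$ by $\Lambda(zR_{E})$.

Suppose first that $\Omega$ is a box.
We count lattice points in residue classes, and apply Selberg's sieve with a small power of $X$ as its level.
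This shows that the sum is $O(\vol(\Omega)X^{3/4})$ for large $T$, with a constant independent of the box.

In general, the union of $\partial\Omega$ and $\overline{\Omega}\setminus\cU$ is a compact set of measure zero.
Cover it by the interiors of finitely many boxes of total volume at most $\varepsilon$.
Choose $W\in\cF(1)$ with compact support in $\cU$,
such that $0\le W\le1_{\Omega}$, with $W=1_{\Omega}$ outside these boxes.
Proposition \ref{smooth} and the upper bound just given show that the sum is
$(\vol(\Omega)/\kappa_{S}+O(\varepsilon))X^{3/4}$ for large $T$.
Since $X^{3/4}=T^{3k}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Completing the square, write
\[
 f(x,y^{2})=f_{0}\bigl((x+\theta y^{2})^{2}-\delta y^{4}\bigr)
\]
with $f_{0},\theta,\delta\in F$. Here $f_{0}\neq0$ and $\delta$ is not a square.
Choose an admissible $S$ such that $f_{0}\in R^{\times}$ and $\theta\in R$.
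The substitution $(x,y)\mapsto(x+\theta y^{2},y)$ preserves $R^{2}$ and the measure,
and it commutes with the scaling by $T$. We apply Theorem \ref{mainS} to the image of
\[
 \Omega\times\prod_{\fp\in S\ \mathrm{finite}}\{(x,y)\in\cO_{\fp}^{2}: f(x,y^{2})\in\cO_{\fp}^{\times}\}.
\]
The pairs for which $f(x,y^{2})$ generates a power of a prime in $S$ number $L^{O(1)}$.
Hence the sum in Theorem \ref{main} is
\[
 \Bigl(\frac{\vol(\Omega)}{\kappa_{S}}\prod_{\fp\in S\ \mathrm{finite}}
 \Bigl(1-\frac{\omega(\fp)}{N\fp^{2}}\Bigr)+o(1)\Bigr)T^{3k}.
\]
Let $\xi$ be the quadratic character of $E/F$.
For $\fp\notin S$ we have $\omega(\fp)=2N\fp-1$ or $1$ according as $\fp$ splits in $E$ or not.
So the factor of $\mathfrak{S}$ at $\fp$ is $1-\xi(\fp)/N\fp$. On the other hand,
\[
 \kappa_{S}=\kappa_{F}\prod_{\fp\in S\ \mathrm{finite}}\Bigl(1-\frac{1}{N\fp}\Bigr)
 \prod_{\fp\notin S}\Bigl(1-\frac{\xi(\fp)}{N\fp}\Bigr)^{-1}.
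\]
This identifies the constant, and shows that $\mathfrak{S}>0$ unless one of its factors vanishes.
Proper prime powers contribute $O(X^{1/2}L^{C})$ and each prime ideal contributes $O(L^{C})$.
The last assertion follows.
\end{proof}

\section{Examples}

In this section we prove Corollary \ref{galois} by means of explicit trinomials.
We assume that every prime of $F$ above $2$ has even residue degree. Put
\[
 P=\frac{x^{2}-\delta y^{4}}{256},
\]
and define $\delta$ and a polynomial $\Phi_{n}(Z)$ by the following table.
In each case, the hypothesis of the corollary says that $\delta$ is not a square in $F$.
\[
\begin{array}{c|c|c|c}
 n&\delta&\Phi_{n}(Z)&\text{discriminant}\\ \hline
 4&-3^{3}&Z^{4}+yZ^{3}+P&P^{2}x^{2}\\
 5&5^{5}&Z^{5}+PZ+Py&P^{4}x^{2}
\end{array}
\]

Replacing $Z$ by $yZ$ turns $\Phi_{n}$ into a multiple of $Z^{4}+Z^{3}+t$ or $Z^{5}+tZ+t$, where $t=P/y^{4}$.
These trinomials have Galois group $S_{n}$ over $\overline{F}(t)$,
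and their discriminant field is $\overline{F}(x/y^{2})$.
So $\Phi_{n}$ has Galois group $A_{n}$ over $F(x,y)$.
By Hilbert's irreducibility theorem, some specialization $(x_{0},y_{0})\in\cO^{2}$ has the same group.
For each cycle type in $A_{n}$, Chebotarev's theorem provides an odd prime, not dividing the discriminant,
modulo which this specialization has that factorization type.

Let $S$ be an admissible set containing these auxiliary primes and all primes above $30$.
At each finite $\fp\in S$, we restrict $(x,y)$ to a compact open subset of $\cO_{\fp}^{2}$
on which $x$ and $P$ are units, as follows.
\begin{itemize}
\item At an auxiliary prime we require $(x,y)\equiv(x_{0},y_{0})\pmod\fp$.
\item At any other odd prime we require $(x,y)\equiv(1,0)\pmod\fp$.
\item At $\fp\mid2$ we take a small neighbourhood of $(\sqrt{\delta+256},1)$.
The square root lies in $F_{\fp}$, because $\delta+256\equiv5\pmod8$ and the residue degree is even.
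\end{itemize}
By Theorem \ref{mainS}, infinitely many prime ideals $\fq\notin S$ of $\cO$
are of the form $P\cO$ for such a pair $(x,y)\in\cO^{2}$.
Note that $\fq\nmid y$, since otherwise $\fq^{2}\mid P$.
Let $M$ be the splitting field of $\Phi_{n}$.
Its Galois group is a subgroup of $A_{n}$ containing every cycle type, so it is $A_{n}$.

The extension $M/F$ is unramified at the finite primes which do not divide $xP$.
Suppose that $\fp\mid x$. Then $\fp\nmid30yP$.
We check below that $\Phi_{n}$ modulo $\fp$ has only one multiple root, and that this root is double.
By Hensel's lemma, the inertia group then lies in the group generated by a transposition.
As it also lies in $A_{n}$, it is trivial.
Thus $\fq$ is the only finite prime which can ramify, and its ramification is tame.

\subsection{Degree 4}
We have $\Phi_{4}'=Z^{2}(4Z+3y)$, and $0$ is not a root of $\Phi_{4}$ modulo $\fp$.
So the only multiple root is $-3y/4$, and it is double.
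Over $F_{\fq}$, the polynomial $\Phi_{4}$ is the product of a linear factor and an Eisenstein cubic.
Hence the inertia groups at $\fq$ have order $3$.
It follows that the cyclic cubic subextension $M_{3}/F$ has conductor $\fq$,
and that the abelian quartic extension $M/M_{3}$ is unramified at all finite primes.
If $F$ is totally imaginary, then $4$ divides the class number of $M_{3}$.
This proves Corollary \ref{galois} (1).

\subsection{Degree 5}
We have $5\Phi_{5}-Z\Phi_{5}'=P(4Z+5y)$ and $\Phi_{5}''=20Z^{3}$.
So the only multiple root modulo $\fp$ is $-5y/4$, and it is double.
At $\fq$ the polynomial $\Phi_{5}$ is Eisenstein, so $\fq$ ramifies, with inertia groups of order $5$.
This proves Corollary \ref{galois} (2).

\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo,
\emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications},
arXiv:2611.16062.

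\bibitem{BM} N. Boston and N. Markin,
\emph{The fewest primes ramified in a $G$-extension of $\Q$},
Ann. Sci. Math. Qu\'ebec \textbf{33} (2009), 145--154.

\bibitem{FoI} \'E. Fouvry and H. Iwaniec,
\emph{Gaussian primes}, Acta Arith. \textbf{79} (1997), 249--287.

\bibitem{FI} J. Friedlander and H. Iwaniec,
\emph{The polynomial $X^{2}+Y^{4}$ captures its primes},
Ann. of Math. (2) \textbf{148} (1998), 945--1040.

\bibitem{FI2} J. Friedlander and H. Iwaniec,
\emph{Asymptotic sieve for primes},
Ann. of Math. (2) \textbf{148} (1998), 1041--1065.

\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin,
\emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{GKM} A. Granville, D. Koukoulopoulos and J. Maynard,
\emph{Sieve weights and their smoothings},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{54} (2021), 1089--1177.

\bibitem{GS} B. Green and M. Sawhney,
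\emph{Primes of the form $p^{2}+nq^{2}$}, arXiv:2410.04189.

\bibitem{HB} D. R. Heath-Brown,
\emph{Primes represented by $x^{3}+2y^{3}$}, Acta Math. \textbf{186} (2001), 1--84.

\bibitem{HBL} D. R. Heath-Brown and X. Li,
\emph{Prime values of $a^{2}+p^{4}$}, Invent. Math. \textbf{208} (2017), 441--499.

\bibitem{HBM} D. R. Heath-Brown and B. Z. Moroz,
\emph{Primes represented by binary cubic forms},
Proc. London Math. Soc. (3) \textbf{84} (2002), 257--288.

\bibitem{Heilbronn} H. Heilbronn,
\emph{On the averages of some arithmetical functions of two variables},
Mathematika \textbf{5} (1958), 1--7.

\bibitem{IK} H. Iwaniec and E. Kowalski,
\emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{Kai} W. Kai,
\emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.

\bibitem{KNS} H. Kisilevsky, D. Neftin and J. Sonn,
\emph{On the minimal ramification problem for semiabelian groups},
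Algebra Number Theory \textbf{4} (2010), 1077--1090.

\bibitem{Maynard} J. Maynard,
\emph{Primes represented by incomplete norm forms}, Forum Math. Pi \textbf{8} (2020), e3.

\bibitem{Merikoski} J. Merikoski,
\emph{The polynomials $X^{2}+(Y^{2}+1)^{2}$ and $X^{2}+(Y^{3}+Z^{3})^{2}$ also capture their primes},
arXiv:2112.03617.

\bibitem{Milovic} D. Milovic,
\emph{The infinitude of $\Q(\sqrt{-p})$ with class number divisible by $16$}, arXiv:1502.00541.

\bibitem{Mitsui} T. Mitsui,
\emph{Generalized prime number theorem}, Jpn. J. Math. \textbf{26} (1956), 1--42.

\bibitem{Tenenbaum} G. Tenenbaum,
\emph{Introduction to analytic and probabilistic number theory}, 3rd ed.,
Grad. Stud. Math. \textbf{163}, Amer. Math. Soc., 2015.

\bibitem{Xiao} S. Y. Xiao,
\emph{Prime values of $f(a,b^{2})$ and $f(a,p^{2})$, $f$ quadratic}, arXiv:2111.04136.

\end{thebibliography}

\end{document}
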